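\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\eps{{\varepsilon}}
\def\dist{{\rm dist}}
\def\E{{\mathbb E}}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cQ{\mathcal Q}
\def\cR{\mathcal R}
\def\cZ{\mathcal Z}
\def\fc{\mathfrak c}
\def\fm{\mathfrak m}
\def\sD{\mathsf D}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\title{Heat transfer through an adiabatic piston}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a heavy piston colliding elastically with finitely many light particles. Each particle moves in a planar dispersing billiard whose shape depends on the position of the piston. We prove that, over times proportional to the mass of the piston, the adiabatic invariants of the particles converge to an explicit diffusion. If the piston is held by a spring, this diffusion brings the system to thermal equilibrium.
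\end{abstract}

\maketitle

\section{Introduction}

The adiabatic piston is a basic test case for the derivation of thermodynamics from mechanics (\cite{Li99, CLS02}). Two gases are separated by a heavy wall with no internal degrees of freedom. The wall conducts no heat while it is held fixed. Once it is released, the system is expected to relax in two stages \cite{GPL03}. First the wall responds to the pressures, and each gas is compressed adiabatically. Then, much more slowly, the fluctuations of the wall carry energy from one gas to the other until the temperatures agree.

For finitely many particles and a piston of mass $\eps^{-2}$, the first stage occurs on the time scale $\eps^{-1}$. It was derived from averaging theory by Neishtadt and Sinai \cite{NS04} and by Wright \cite{W07}. The second stage should occur on the scale $\eps^{-2}$. Equations for this regime were proposed in the physics literature (\cite{O79, BR93, J95}, see also \cite{GRT12}), but we are not aware of a proof for a deterministic system with elastic collisions.

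The closest rigorous results known to us are the following. Chernov and Dolgopyat \cite{CD09} follow a heavy disk and one light particle in a dispersing billiard up to times of order $\eps^{-4/3}$, before any appreciable energy is exchanged. Dolgopyat and Liverani \cite{DL11} obtain a diffusion for the energies of weakly coupled geodesic flows. Longer time scales, several light particles and the piston are all among the open problems in \cite[Chapter 9]{CD09}. Here we derive the second stage, for any finite number of particles, when the chambers are dispersing billiards with smooth boundaries and finite horizon.

Our main step resembles the work of Dolgopyat and N\'andori \cite{DN18} on global mixing. Suppose that during the last leg of its evolution a mechanical system is close to an extension of a hyperbolic map, and that this extension satisfies a local limit theorem. They show that the expectation of an observable which does not decay along the fibers then forgets the initial condition. Their proof also thickens unstable curves into Hopf brushes, so that the invariance of the measure can be applied to them.

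We use such a thickening in Lemma \ref{LmEqui}. Our main step is as follows. One collision changes an adiabatic invariant by $O(\eps)$, and we need the mean of this change up to $o(\eps^2)$. This mean is a second order effect for which we have no formula. A priori it could depend on the moment of the collision in an arbitrary way. We treat it as a global observable for the $\mathbb R$-extension of the billiard map by the free path. A local limit estimate for this extension shows that only a local average of the observable matters. That average is then found from the invariance of the measure. Invariance also replaces the multidimensional growth lemma which several particles would otherwise require.

The results are stated in Section \ref{ScResults}. The next three sections deal with one particle. Section \ref{ScPrel} develops the geometry of moving scatterers, Section \ref{ScFrozen} contains the estimates for a fixed table, and Section \ref{ScDrift} computes the drift when the motion of the piston is prescribed. In Section \ref{ScFull} we transfer these estimates to the full system. The theorems are proven in Section \ref{ScProofs}. Section \ref{ScConcl} lists some questions which remain open.

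\section{Results}
\label{ScResults}

\subsection{The model.}
Let $\cQ$ be an open interval. For $k=1,\dots,K$ and $Q\in\cQ$, let $\cD_k(Q)$ be the torus $\mathbb T^2$ with finitely many disjoint convex scatterers removed. The boundaries have positive curvature and are $C^\infty$ jointly in the point and in $Q$. The horizon is finite: every line enters the interior of a scatterer. Particle $k$ has unit mass and moves freely in $\cD_k(Q)$ with velocity $v_k$. Some of the tables may coincide. The particles do not collide with each other.

The piston has position $Q$, mass $\eps^{-2}$ and a smooth potential energy $U(Q)$, which may be zero. Between collisions $\dot Q=\eps P$ and $\dot P=-\eps U'(Q)$. Let $\mathbf n$ be the outer normal of a scatterer, and let $V$ be the rate at which its boundary moves along $\mathbf n$ as $Q$ increases. An elastic collision is given by
$$ v\mapsto v+\mathsf j\,\mathbf n,\qquad P\mapsto P-\eps V\mathsf j,\qquad
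\mathsf j=\frac{2(\eps VP-v\cdot\mathbf n)}{1+\eps^2V^2}. $$
We fix the energy $\frac12P^2+U+\frac12\sum|v_k|^2=\cE$. The flow preserves the microcanonical measure $\mu$, which does not depend on $\eps$.

Let $A_k(Q)$ be the area of $\cD_k(Q)$. The {\em adiabatic invariants} and the effective potential are
$$ I_k=|v_k|\sqrt{A_k(Q)},\qquad U_I(Q)=U(Q)+\sum_k\frac{I_k^2}{2A_k(Q)}. $$
We assume that the effective potential has a single well:

\smallskip
(A1) $U_I''>0$ on $\cQ$ for all $I\in(0,\infty)^K$.
\smallskip

Let $\Omega$ be the open set of those $I\in(0,\infty)^K$ for which $\{U_I\le\cE\}$ is a compact interval of positive length. For $I\in\Omega$ the first stage is the periodic motion with Hamiltonian $\frac12P^2+U_I(Q)$. Denote its period by $\mathcal T(I)$ and the time average over it by $\langle\cdot\rangle_I$. The marginal of $\mu$ on $\Omega$ has density proportional to
$$\rho(I)=\mathcal T(I)\prod_kI_k.$$

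Now fix $Q$ and consider the usual collision map $T_*$ of $\cD_k(Q)$. Let $\varphi$ be the collision angle, $\ell$ the free path and $\nu$ the smooth invariant probability measure. Put
$$ \xi_k=\sqrt{A_k}\Big(2V\cos\varphi+\frac{A_k'}{2A_k}\,\ell\Big),\qquad
\omega_k=\frac{|\partial\cD_k|}{\pi A_k^{3/2}}, $$
where $V$ and $\varphi$ refer to the end of the flight. We have $\nu(\ell)=\pi A_k/|\partial\cD_k|$ and $\nu(2V\cos\varphi)=-\pi A_k'/(2|\partial\cD_k|)$. Hence $\nu(\xi_k)=0$, and $I_k\omega_k$ is the collision rate of particle $k$. The variance
$$\sigma_k^2(Q)=\sum_{j\in\mathbb Z}\nu(\xi_k\cdot\xi_k\circ T_*^j)$$
is continuous in $Q$ (see \S\ref{SSEqui}). Our second assumption is

\smallskip
(A2) each $\sigma_k^2$ is positive on a dense subset of $\cQ$.

\subsection{The diffusion limit.}
Define
\begin{equation}
\label{Gen}
a_k(I)=I_k\big\langle P^2\sigma_k^2\omega_k\big\rangle_I,\qquad
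\cL=\frac1{2\rho}\sum_k\partial_k(\rho\,a_k\,\partial_k).
\end{equation}
Note that $\rho a_k=2I_k\prod_lI_l\int\sqrt{2(\cE-U_I)_+}\,\sigma_k^2\omega_k\,dQ$ is positive and $C^1$ on $\Omega$. So $\cL$ is elliptic with continuous coefficients. It determines a unique diffusion up to the exit from $\Omega$ (\cite{SV79}).

\begin{theorem}
\label{ThMain}
Assume (A1) and (A2). Let $\Omega'$ be a smooth domain with compact closure in $\Omega$. Let the initial state have a fixed law which is absolutely continuous with respect to $\mu$ and is carried by $\{I\in\Omega'\}$. Then, as $\eps\to0$, the process $I(t/\eps^2)$ stopped on leaving $\Omega'$ converges in law to the diffusion with generator $\cL$ stopped on leaving $\Omega'$.
\end{theorem}

If the piston is confined, no stopping is needed. We write $\mathbf x(t)$ for the full state and normalize $\mu$.

\begin{theorem}
\label{ThTherm}
Assume (A2). Suppose that $U''>0$, that $(1/A_k)''\ge0$ for all $k$, and that $\{U\le\cE\}$ is a compact interval of positive length. Then for every initial law absolutely continuous with respect to $\mu$ the following holds.

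(a) The diffusion never leaves $\Omega$, and $I(t/\eps^2)$ converges to it in law.

(b) For every continuous function $f$ on the phase space,
$$ \lim_{t\to\infty}\limsup_{\eps\to0}\,\E\Big|\frac1t\int_0^tf(\mathbf x(s/\eps^2))\,ds-\mu(f)\Big|=0. $$
In particular, the time averaged kinetic energies of all particles approach a common value, which is twice that of the piston.
\end{theorem}

\subsection{Examples.}
The following criterion, proven in \S\ref{SSEqui}, makes (A2) easy to check. Suppose that $\cD_k(Q)$ has a non-grazing periodic orbit of length $\Lambda(Q)$. Then
\begin{equation}
\label{Crit}
\frac{d}{dQ}\frac{\Lambda}{\sqrt{A_k}}\ne0\quad\Longrightarrow\quad\sigma_k^2(Q)>0.
\end{equation}

\begin{ex}
Take two planar chambers pierced by a rigid tapered plunger. Its cross section is a disk of radius $r_0+Q$ in the first chamber and of radius $r_0-Q$ in the second. Pushing the plunger compresses one gas and expands the other. Each chamber may contain any number of particles. The areas are concave in $Q$, so (A1) holds with $U=0$. Applying \eqref{Crit} to the period two orbit between the disk and the nearest scatterer gives (A2). With a sufficiently stiff spring Theorem \ref{ThTherm} applies, so the two gases reach the same temperature.
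\end{ex}

\begin{ex}
Let the piston be a heavy disk inside a Sinai billiard, sliding along a straight wire and held by a spring. This is the system of \cite{CD09} with a constrained disk and $K$ light particles. The area is constant, and the same periodic orbit gives (A2). Theorem \ref{ThTherm} describes how the disk comes to equilibrium with the particles.
\end{ex}

\section{Preliminaries on billiards with moving scatterers.}
\label{ScPrel}

In Sections \ref{ScPrel}--\ref{ScDrift} there is one particle, and we drop the index $k$. The variables $Q$, $P$ and the speed $v$ stay in a compact set on which $v>0$. The constants $C,c>0$ and $\vartheta<1$ are uniform on this set and may change from line to line. We put
$$ L=\lceil\ln^4\eps\rceil,\qquad n=\lfloor\eps^{-1/100}\rfloor,\qquad r=n+3L,\qquad\lambda=\eps^{1/10}. $$

\subsection{Coordinates.}
Lift the table to the plane. Choose points $o_i$ near the scatterers $O_i$, periodically and independently of $Q$. Let $e(\theta)=(\cos\theta,\sin\theta)$ and $e^\perp=e'$. A particle which has left $O_i$ moves along
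$$ o_i+b\,e^\perp(\theta)+v(t-\tau)e(\theta). $$
Its state consists of $x=(i,\theta,b)$ and $z=(Q,P,v)$. Here $(Q,P)$ is the value at time $\tau$ of the current free motion of the piston. We let the inverse mass $\kappa$ of the piston be either $\eps^2$ or $0$, always keeping $\dot Q=\eps P$.

The distance from the particle to a scatterer has positive second derivative whenever its first derivative is small. So the particle cannot hit the same scatterer twice in a row. Suppose that it next hits $O_{i_1}$ at the point $\gamma$ with normal $e(\alpha)$. The new direction is $\theta_1=2\alpha-\theta-\pi+O(\eps)$, with a smooth error. We may therefore use $\theta_1$ in place of $\alpha$, and the collision takes the form
\begin{equation}
\label{Step}
\begin{gathered}
b=B(\theta,\theta_1,p),\qquad b_1=B_1(\theta,\theta_1,p),\qquad \tau_1=\tau+Y(\theta,\theta_1,p)/v,\\
z_1=z+\eps\,\mathsf Z(\theta,\theta_1,z,\eps),\qquad\text{where } p=(Q,\eps P/v,\kappa,\kappa/v^2).
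\end{gathered}
\end{equation}
These functions depend on $(i,i_1)$. They are smooth for all $\theta,\theta_1$, {\em including grazing collisions}.

At $p=(Q,0,0,0)$ we have
$$B=(\gamma-o_i)\cdot e^\perp(\theta),\qquad B_1=(\gamma-o_{i_1})\cdot e^\perp(\theta_1),$$
$$Y=(\gamma-o_i)\cdot e(\theta)-(\gamma-o_{i_1})\cdot e(\theta_1).$$
Put $\fc=\sin\frac{\theta_1-\theta}2$, and let $a$ be $\fc/2$ times the radius of curvature at $\gamma$. Differentiating,
\begin{equation}
\label{Der}
\begin{gathered}
\partial_\theta B=-(\gamma-o_i)\cdot e(\theta)-a,\qquad\partial_{\theta_1}B=-a,\qquad\partial_\theta Y=B,\\
\partial_{\theta_1}B_1=-(\gamma-o_{i_1})\cdot e(\theta_1)+a,\qquad\partial_\theta B_1=a,\qquad\partial_{\theta_1}Y=-B_1.
\end{gathered}
\end{equation}
For general $p$, the derivative $\partial_\alpha b$ is a positive multiple of the relative normal velocity. This velocity vanishes exactly when there is no deflection. Hence collisions correspond to $0<\theta_1-\theta<2\pi$, and there $-\partial_{\theta_1}B\asymp\fc$. In particular, the trajectory meets $O_{i_1}$ if and only if
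\begin{equation}
\label{Hit}
B(\theta,\theta+2\pi,p)<b<B(\theta,\theta,p).
\end{equation}

We use three maps.
\begin{itemize}
\item The {\em recoil} map $\hat T$ has $\kappa=\eps^2$.
\item The {\em driven} map $T$ has $\kappa=0$, so $P$ is constant.
\item The map $T_*$ {\em frozen at} $Q_*$ uses $p=(Q_*,0,0,0)$, keeps $P$ and $v$ constant, and sets $Q_1=Q+\eps PY/v$.
\end{itemize}
For all three, $Q_1=Q+\eps PY/v+O(\eps^2)$ with a smooth error. Fix $\delta_*$ much smaller than the gaps between scatterers. We define the maps for all lines passing within $\delta_*$ of $O_i$, by taking the first subsequent collision with another scatterer.

\subsection{Fronts.}
The next notion is a version of the standard pairs of \cite{CD09}. Following \cite{R83}, we use densities of bounded variation, so no homogeneity strips are needed.

\begin{defn}
A {\em front} $W$ is a $C^2$ curve $\theta\mapsto(i,\theta,b(\theta),z(\theta))$ over an interval of length $|W|\le\delta_0$ such that
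$$ 0\le b'+(q-o_i)\cdot e(\theta)\le C_1,\quad|z'|\le C_1\eps,\quad|b''|\le C_2,\quad|z''|\le C_3\eps. $$
Here $q$ is some point of the line within $\delta_*$ of $O_i$. The front carries the measure $d\theta$. A {\em family} $\cG$ is a measure on the set of fronts. Its mass is $|\cG|=\int|W|\,d\cG$, and its number of fronts is $\cZ(\cG)=\int d\cG$.
\end{defn}

The first inequality says that the rays diverge from a focus behind $q$. A density $g$ on a front defines a family, namely the components of the sets $\{g>y\}$ with the measure $dy$. This family has $\cZ\le\sup g+\int|g'|$. Also, a bound on $\int_{W'}f$ for all subfronts $W'\subset W$ gives a bound on $\int_Wwf$ with an extra factor $C\|w\|_{C^1}$, by integration by parts. We refer to such $w$ as {\em weights}.

\begin{lemma}[Growth Lemma]
\label{LmGrowth}
Let $C_1\ll C_2\ll C_3$ be large, and let $\delta_0$ and then $\eps$ be small. Each of the three maps sends a family $\cG$ to a family with
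$$\cZ\le\vartheta\cZ(\cG)+C|\cG|.$$
The new fronts satisfy the defining inequalities with a fixed margin.
\end{lemma}

Small perturbations of fronts with such a margin are again fronts. We will only perturb fronts of this kind.

\begin{proof}
Fix a scatterer reached by $W$. By \eqref{Der}, the $\theta$-derivative of $b(\theta)-B(\theta,\theta_1,p(\theta))$ is
$$\sD=\ell^*+a+O(\eps),$$
where $\ell^*=b'+(\gamma-o_i)\cdot e(\theta)\ge c$ is the distance from the focus to the collision. Hence $\theta=\psi(\theta_1)$ with
$$ g:=-\psi'=-\partial_{\theta_1}B/\sD=\frac a{\ell^*+a}+O(\eps),\qquad g\asymp\fc,\qquad g\le\vartheta. $$
The image is a graph over $\theta_1$ with density $g$. Differentiating \eqref{Step},
$$ b_1'+(\gamma-o_{i_1})\cdot e(\theta_1)=a(1-g)+O(\eps),\qquad|z_1'|\le g|z'|+C\eps, $$
$$ |b_1''|\le g^3|b''|+C,\qquad|z_1''|\le g^2|z''|+C\eps. $$
For small $\eps$, each constant here depends only on the $C_i$ preceding the one being checked. So the class of fronts is invariant, with a margin. Also $|g'|\le C$.

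The differences between $b(\theta)$ and the two bounds in \eqref{Hit} have derivative at least $c$ wherever they are small. Hence $W$ splits into boundedly many intervals according to the first scatterer hit. Each of these scatterers, except the farthest one, is missed by some ray of $W$. On such a scatterer $\fc\le C\sqrt{\delta_0}$. Since $\theta_1-\psi$ increases at rate at least $1$ and $g\asymp\fc$, each image interval has length at most $C\sqrt{\delta_0}$. Thus the densities $g$ produce at most $\vartheta+C\sqrt{\delta_0}<1$ fronts. Cutting them to length $\delta_0$ adds at most $|W|/\delta_0$.
\end{proof}

\subsection{Matching.}
The next lemma plays the role of the shadowing arguments in \cite{CD09}. Let $W,\tilde W$ be fronts over the same scatterer and the same interval. Apply one of the three maps to each. Put
$$ d=\|b-\tilde b\|_\infty,\qquad d'=\|b'-\tilde b'\|_\infty,\qquad\pi=\|p-\tilde p\|_{C^1}. $$

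\begin{lemma}
\label{LmMatch}
If $d,d',\pi$ are small, the images can be written as $\cM+\cR$ and $\tilde\cM+\tilde\cR$ with the following properties. The fronts of $\cM$ and $\tilde\cM$ are paired over common intervals and obey the Growth Lemma. On each pair
$$ |\psi-\tilde\psi|\le C(d+\pi),\qquad|\psi'-\tilde\psi'|\le C(d+d'+\pi),$$
$$ d_1\le\vartheta d+C\pi,\qquad d_1'\le\vartheta d'+C(d+\pi). $$
The remainders have $\cZ\le C$ and mass at most $C(d+\pi+d'|W|)$.
\end{lemma}

\begin{proof}
By the transversality in the previous proof, the intervals of first hit for the two fronts differ by $O(d+\pi)$. Let $\psi(\theta_1)$ be farther than $C'(d+\pi)$ from their ends, where $C'$ is large. Since $\sD\ge c$, the equation for $\tilde W$ has a solution $\tilde\psi(\theta_1)$ with $|\psi-\tilde\psi|\le(d+C\pi)/\min\sD$. It is a genuine collision, because $\fc^2\ge cC'(d+\pi)$.

The bound on $d_1$ follows from $\partial_\theta B_1/\sD=g+O(\delta_0)$. The slope $b'$ enters $g$ only through $\sD$. Therefore $|g-\tilde g|\le Cgd'+C(d+\pi)$ and $\partial b_1'/\partial b'=g^2+O(\eps)$. Let $\cM$ and $\tilde\cM$ be generated by the density $\min(g,\tilde g)$ on the common part of the image intervals. They are counted as in Lemma \ref{LmGrowth}. The remaining densities have bounded variation and the stated mass.
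\end{proof}

We iterate the lemma on the paired fronts, using the index $j$ for step $j$. Then
\begin{equation}
\label{Iter}
d_j+d_j'\le C\vartheta^j(d+d')+C\max_{i<j}\pi_i.
\end{equation}
To follow the slow variables, let
$$y=\eps^{-1}\|Q-\tilde Q\|_{C^1},\qquad y'=\|(P,v)-(\tilde P,\tilde v)\|_{C^1},$$
and $\dist(W,\tilde W)=d+d'+y+y'$. Since $|\psi'|\le1$, \eqref{Step} gives
\begin{equation}
\label{Center}
y'_{j+1}\le y'_j+C\eps,\qquad y_{j+1}\le y_j+C(y_j'+d_j+d_j'+\pi_j+\eps).
\end{equation}
There are three cases.

(a) If neither map is frozen, then $\pi_j\le C\eps(y_j+y'_j+\eps)$. By induction,
$$\pi_j\le C(j+1)^2\eps\,(\dist(W,\tilde W)+\eps)\quad\text{for }j\le r.$$

(b) If one map is frozen at $Q_*$ and $|Q-Q_*|\le m\eps$ initially, then $\pi_j\le Cm\eps$ for $j\le m$.

(c) If both maps are frozen at the same $Q_*$, then $\pi_j=0$. The total mass of all the remainders is at most $C(d+d'|W|)$.

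\section{The frozen billiard.}
\label{ScFrozen}

In this section we drop the slow variables and work modulo $\mathbb Z^2$. The measure $\nu$ is the normalization of $d\theta\,db$ on the lines meeting $O_i$. It is a family with $\cZ\le C$, made of pencils of rays issued from boundary points.

The only quantitative mixing result which we quote is \cite[Theorem 3]{SYZ13}. It applies to tables with uniform bounds on curvature, smoothness, gaps and horizon, and hence to $\cD(Q_*)$ with $Q_*$ in a compact interval. For functions Lipschitz in the usual collision coordinates it gives
\begin{equation}
\label{SYZ}
|\nu(f_1\cdot f_2\circ T_*^j)-\nu(f_1)\nu(f_2)|\le C\vartheta^j\|f_1\|_{Lip}\|f_2\|_{Lip}.
\end{equation}

\subsection{Equidistribution.}
\label{SSEqui}
An observable has {\em order $m$} if, for each sequence of scatterers, it is a Lipschitz function of $b_0,\theta_0,\dots,\theta_m$. Its norm is the largest of these Lipschitz norms.

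\begin{lemma}
\label{LmEqui}
If $f$ has order $m$ and norm at most $1$, and $j\ge m^3$, then
$$\Big|\int_Wf\circ T_*^j-|W|\nu(f)\Big|\le Ce^{-m}.$$
\end{lemma}

\begin{proof}
Let $h=e^{-m}$. We may replace $W$ by a front of $T_*W$. Multiply it by a cutoff with slope $C/h$ which vanishes within $h$ of the ends. This costs $Ch$. On the support $\fc\ge ch$, so $b$ is $ch^2$ away from the edge of the support of $\nu$.

Now form a brush, by averaging the translates of the front in the $b$ direction with a smooth kernel of width $h^3$. By case (c) of matching, this changes the integral by $O(h)$. The brush has a density with respect to $\nu$ which is bounded by $Ch^{-3}$ and has Lipschitz norm at most $Ch^{-7}$.

Consider the points whose first $m$ iterates stay $h^5$ away from the singularities. Their complement has measure at most $Cmh^5$. On these points $f$ has Lipschitz norm at most $e^{Cm^2}$, since $\|DT_*\|$ is at most $C$ divided by the distance to the singularities (\cite{CM06}). Extend $f$ from this set with the same norm and apply \eqref{SYZ}.
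\end{proof}

Let $f_1,f_2$ have bounded order and $\nu(f_2)=0$. After boundedly many steps $f_1$ is a weight on each front. So
\begin{equation}
\label{Corr}
\Big|\int_Wf_1\cdot f_2\circ T_*^j\Big|\le Ce^{-cj^{1/3}}.
\end{equation}
Using \eqref{Corr} for $m-j>m^{1/4}$ and Lemma \ref{LmEqui} for the other $j$, we get
\begin{equation}
\label{GK}
\int_W\sum_{j<m}f_1\circ T_*^j\cdot f_2\circ T_*^m=|W|\sum_{j\ge1}\nu(f_1\cdot f_2\circ T_*^j)+O(e^{-m^c}).
\end{equation}
The series converges uniformly in $Q_*$. So its sum is continuous in $Q_*$ for the observables used in this paper.

\begin{proof}[Proof of \eqref{Crit}]
This is a Liv\v sic type argument, cf.\ \cite{BSC91}. The sum of $\xi$ over the orbit is $S=-A\frac d{dQ}(\Lambda/\sqrt A)$. If $\sigma^2=0$, then $\xi=f\circ T_*-f$ with $f\in L^2$ and $\nu(f)=0$. For a family $\cG$ with bounded density, mixing and \eqref{Corr} give
$$\int_\cG f=-\sum_{j\ge0}\int_\cG\xi\circ T_*^j=O(\cZ(\cG)).$$
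The same bound holds for time reversals of families.

Let $E_m$ be the set of points which return to a small Markov rectangle around the orbit for $m$ consecutive periods. Its image after $m$ periods is a family with $\cZ\le C\nu(E_m)$, and $E_m$ is the reversal of such a family. So the sum of $\xi$ over $m$ periods has bounded average on $E_m$. This sum equals $mS+O(1)$, so $S=0$.
\end{proof}

\subsection{A local limit estimate.}
Extend $T_*$ by a {\em phase} $u\in\mathbb R$, with $u_1=u+Y$. A front now carries a $C^2$ function $u(\theta)$. By \eqref{Der},
\begin{equation}
\label{Leg}
u_1'+b_1=\psi'\cdot(u'+b)\circ\psi.
\end{equation}
So $u'+b$ decays exponentially, together with its derivative. If $u',u''$ are bounded, then in case (c) of matching $\|u-\tilde u\|_{C^1}$ increases by at most $C(d+d')$ in total.

The next lemma uses the method of \cite{D98, L04, C07}. We give a proof because we need uniformity in $Q_*$.

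\begin{lemma}
\label{LmTwist}
Let $n$ be large, $n^{-1/4}\le|s|\le2n^{1/100}$ and $|u'|,|u''|\le n$. For every Lipschitz function $f(i,\theta,b)$,
$$\Big|\int_W(fe^{isu})\circ T_*^n\Big|\le\|f\|_{Lip}\,e^{-n^{1/10}}.$$
\end{lemma}

\begin{proof}
Let $\|f\|_{Lip}=1$, $m=\lfloor n^{1/5}\rfloor$ and $H=2\pi/\lfloor n^{1/100}\rfloor$. Let $\alpha_j$ be the supremum of $|\int_\cG(fe^{isu})\circ T_*^j|$ over the families of such fronts with $|\cG|\le1$ and $\cZ(\cG)\le n$. Since $s^2H^5n/m\ge cn^{1/4}$, it suffices to prove
\begin{equation}
\label{Contr}
\alpha_{j+2m}\le(1-cs^2H^5)\alpha_j+e^{-cm}.
\end{equation}
We may assume $|\cG|\ge1/2$, since otherwise the integral is at most $\alpha_j/2$.

\medskip
{\bf Step 1: Pairing.} The family $T_*^m\cG$ has $\cZ\le C$ and $|u'+b|\le C\vartheta^m$. By Lemma \ref{LmEqui}, it gives mass at most $CH^3$ to any square of side $CH^{3/2}$ in the $(\theta,b)$ plane.

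Cut its fronts along a grid of step $H$. The incomplete pieces have mass $O(H)$. Fix a small $\varsigma$. Group the complete pieces by the scatterer, the cell, and the values of $b$ and $b'$ at the center of the cell, up to $\varsigma H$ and $\varsigma$ respectively. There are $O(H^{-2})$ groups. So those of mass at least $H^{9/4}$ carry almost all the mass.

Within a group, consider the pieces whose central value of $b$ lies in a given interval of length $H^{3/2}$. A fraction $H^{1/2}$ of their mass lies in one square as above. So their mass is at most $CH^{5/2}$. Order a heavy group by the central value, and pair its lowest third with its highest third. We obtain pairs of total mass at least $1/4$, with
$$H^{3/2}\le d\le C\varsigma H,\qquad d'\le C\varsigma.$$

{\bf Step 2: The phase difference.} Match each pair for $m$ more steps. If $\varsigma$ is small, the remainders have mass at most $H/2$. Let $E_l=\tilde u-u$ at step $l$. By \eqref{Der}, the function $\theta\mapsto\tilde u(\theta)+Y(\theta,\theta_1)$ has derivative $O(\vartheta^m)$ at $\tilde\psi(\theta_1)$. Hence
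$$E_{l+1}=E_l\circ\psi+O(d_l^2+\vartheta^md_l).$$
Therefore $E_m=E_0(\theta)+O(d^2)$, where $\theta$ is the initial angle.

Next, $E_0'=b-\tilde b+O(\vartheta^m)$ is affine up to $O(H^2)$. So $E_0$ is within $CH^3$ of a polynomial of degree at most two, whose oscillation on the cell is of order $dH$. Such a polynomial is $cdH$ away from any given value outside a set of length $H/4$. Here $c$ does not depend on $\varsigma$, while $d^2+H^3\le C\varsigma dH$. Also $|s|dH\ll1$. Thus, on a matched part of mass at least $H/4$,
$$|1+e^{isE_m}|\le2-cs^2H^5.$$

{\bf Step 3: Cancellation.} A final pair has $d_m+d_m'\le C\vartheta^m$, and $E_m$ is constant on it up to $C\vartheta^m$. By case (c), the integrals of $(fe^{isu})\circ T_*^j$ over its two fronts differ by the factor $e^{isE_m}$, up to an error $Cn\vartheta^m$. Replace the pair by one front with coefficient $|1+e^{isE_m}|$ and a shifted phase. Together with the remainders and the unpaired pieces, this gives a family of mass at most $1-cs^2H^5$ with $\cZ\le Cm/H\le n/2$. This proves \eqref{Contr}.
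\end{proof}

\section{The drift in the driven billiard.}
\label{ScDrift}

In this section $P$ is constant on each front. Let $I=v\sqrt{A(Q)}$. For the driven map
$$I_1-I=\eps P\,\eta(\theta,\theta_1,p),$$
where $\eta$ is smooth. At $p=(Q,0,0,0)$ the function $\eta$ equals $\xi$ with $\ell$ replaced by $Y$, and $Y-\ell$ is a coboundary. So $\nu(\eta)=0$, the variance of $\eta$ is $\sigma^2$, and $\nu(Y)=1/(\omega\sqrt A)$.

\begin{lemma}
\label{LmCrude}
For $m\le r$,
$$\Big|\int_W\eta\circ T^m\Big|\le Ce^{-cm^{1/3}}+\eps L^C,\qquad
\Big|\int_W\Big(Y\circ T^L-\frac1{\omega\sqrt A}\Big)\Big|\le\eps L^C.$$
If $2L\le m\le r$, then $|\int_\cG\eta\circ T^m|\le\eps L^C|\cG|+\eps^{10}\cZ(\cG)$.
\end{lemma}

\begin{proof}
For $m\le L$, match with the frozen map as in case (b) and use Lemma \ref{LmEqui}. For $m>L$, apply this to the fronts at step $m-L$. If $m\ge2L$, their number is at most $C|\cG|+\vartheta^L\cZ(\cG)$.
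\end{proof}

The bound $\eps L^C$ just misses the order of the drift. The next proposition is the main step of the paper. Let $k_\eps$ be an even smooth probability kernel of width $\eps^{1/3}$.

\begin{proposition}
\label{PrDrift}
There are continuous functions $D(Q)$ and $F(Q)$ with the following property. Fix $C_0$. Given $\eps$, $I_*$ and $P_*$ with $|P_*|\ge L^{-C_0}$, there is a function $h(Q)$ with $|h|\le L^C$ and $|h'|\le L^C\eps^{-1}n^{-1/10}$ such that

(a) for each front with $|P-P_*|+|I-I_*|\le C\lambda$,
$$\int_W\eta\circ T^r=\frac{\eps P_*}{I_*}\int_W\frac{h(Q)}{\omega(Q)}+O(\eps n^{-c});$$

(b) $h*k_\eps=D*k_\eps+(F*k_\eps)'+O(n^{-c})$.
\end{proposition}

\begin{proof}
{\bf Step 1: The drift as an observable.} Put $\Phi(W)=\eps^{-1}\int_W\eta\circ T^{3L}$. We claim that, for fronts over a common interval,
\begin{equation}
\label{Reg}
|\Phi(W)|\le L^C,\qquad|\Phi(W)-\Phi(\tilde W)|\le L^C(\dist(W,\tilde W)+\eps).
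\end{equation}
The first bound is Lemma \ref{LmCrude}. For the second we may assume that $\mathsf d=\dist(W,\tilde W)+\eps$ is small. Match the fronts. By case (a), $\pi_j\le L^C\eps\mathsf d$.

The remainders created during the first $L$ steps have mass at most $L^C\mathsf d$. At least $2L$ steps are left for them, so by Lemma \ref{LmCrude} they contribute $L^C\mathsf d$. After step $L$ we have $d_j+d_j'\le L^C\eps\mathsf d$ by \eqref{Iter}. So the later remainders have mass at most $L^C\eps\mathsf d$, and on the final pairs the values of $\eta$ differ by at most the same amount. This proves \eqref{Reg}.

\medskip
{\bf Step 2: Passing to the extension.} Fix $Q_*$ and put $v_*=I_*/\sqrt{A(Q_*)}$. Identify $(x,u)$ with the state $(x,Q_*+\eps P_*u/v_*,P_*,v_*)$. The frozen map then becomes the extension from Section \ref{ScFrozen}.

Let $W$ be as in (a), with $|Q-Q_*|\le\eps n^{1/10}$. Let $W_*$ have the same $b$ and $Q$, but $(P,v)=(P_*,v_*)$. Its phase is at most $L^Cn^{1/10}$ in $C^2$. Match $T^nW$ with $T_*^nW_*$. By case (b) and \eqref{Center}, the pairs are at distance at most $Cn\lambda$, and the remainders have mass at most $Cn^2\eps$. Hence, by \eqref{Reg} and Lemma \ref{LmCrude},
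$$\eps^{-1}\int_W\eta\circ T^r=\int_{W_*}\phi\circ T_*^n+O(n^{-1}).$$
Here $\phi(x,u)$ is $\eps^{-1}\eta\circ T^{3L}$ multiplied by a smooth cutoff, equal to $1$ for $|u|\le n^2$ and to $0$ for $|u|\ge2n^2$. We have $|\phi|\le C/\eps$, and the integrals of $\phi$ over fronts satisfy \eqref{Reg}.

\medskip
{\bf Step 3: Forgetting the initial front.} Let $J$ be a Schwartz function whose Fourier transform equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Write $J_y(u)=y^{-1}J(u/y)$. Put $y_1=n^{-1/100}$ and $y_2=n^{1/4}$. Convolving in $u$, we split
$$\phi=(\phi-\phi*J_{y_1})+\phi*(J_{y_1}-J_{y_2})+\phi*J_{y_2}.$$
The first term contributes at most $L^Cy_1$, by \eqref{Reg} and the Growth Lemma.

In the second term, mollify $\phi$ in $(\theta,b)$ at scale $\eps^5$. This amounts to averaging over translated fronts. By \eqref{Reg} and the bound on $|\phi|$ it costs $\eps L^C$. The result is a superposition of functions $f_s(x)e^{isu}$, with $n^{-1/4}\le|s|\le2n^{1/100}$ and $\|f_s\|_{Lip}\le\eps^{-C}$. By Lemma \ref{LmTwist} its contribution is smaller than any power of $\eps$.

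The third term contributes $\int_{T_*^LW_*}\phi^*$, where $\phi^*=(\phi*J_{y_2})\circ T_*^{n-L}$. Since $T_*$ commutes with shifts of $u$, the integral of $\partial_u\phi^*$ over any front is at most $L^C/y_2$. Write
$$\phi^*(x,u)-\phi^*(x,0)=\int_0^1u\,\partial_u\phi^*(x,yu)\,dy,$$
and treat the factor $u$ as a weight. We see that $\phi^*$ may be replaced by $\phi^*(\cdot,0)$ at the cost $L^Cn^{1/10}/y_2$. By case (c) and \eqref{Reg}, the latter function can again be mollified at scale $\eps^5$ at the cost $\eps L^C$. Lemma \ref{LmEqui} now applies to it. We conclude that
$$\eps^{-1}\int_W\eta\circ T^r=\mathsf h(Q_*)|W|+O(n^{-c}),$$
where $\mathsf h(Q_*)$ does not depend on $W$.

Taking $|W|=\delta_0$ shows that $|\mathsf h|\le L^C$. It also shows that $\mathsf h$ changes by $O(n^{-c})$ over intervals of length $\eps n^{1/10}/2$. Mollify $\mathsf h$ at this scale and put $h=\omega I_*\mathsf h/P_*$. This proves (a).

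\medskip
{\bf Step 4: Identifying the average.} Take $P=P_*$ and put $\beta=\eps P_*$. The map $T$ is a Poincar\'e map of a volume preserving flow. So it preserves the measure $\fm=v^2\,d\theta\,db\,dv\,dQ$ on the states following a collision. This measure is a union of pencils with Lipschitz densities. We normalize it so that its marginal is $(1+O(\eps))I^2\omega\,dI\,dQ$.

Let $\chi(Q,I)=k_\eps(Q-Q_0)k(I-I_*)$, where $k$ is an even smooth probability kernel of width $\lambda$. We claim that
\begin{equation}
\label{Inv}
\int\chi\cdot\eta\circ T^r\,d\fm=\beta\int\big(\mathsf a(Q)I^2\partial_I\chi+\mathsf c(Q)I\,\partial_Q\chi\big)\,dI\,dQ+O(\eps^{7/6}),
\end{equation}
where $\mathsf a,\mathsf c$ are continuous and do not depend on $\eps,P_*,I_*$.

Write $X_j=(Q,I)\circ T^j$ and expand
$$\chi(X_0)=\chi(X_r)-\nabla\chi(X_0)\cdot(X_r-X_0)+\dots$$
The Taylor remainder contributes $O(r^2\eps^2\eps^{-2/3})$. The components of $X_r-X_0$ are $\beta\sum_{j<r}(Y/v)\circ T^j$ and $\beta\sum_{j<r}\eta\circ T^j$. Match with the frozen map and use \eqref{GK}. This evaluates their correlations with $\eta\circ T^r$ up to $O(r^3\eps^2)$, and it does so for every choice of $Q_*$ within $C\eps$ of the front. So the gradient term has the form stated in \eqref{Inv}.

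By invariance, the remaining term equals $\int\chi\eta\,d\fm$. To evaluate it, use the physical value $I(t)=|v(t)|\sqrt{A(Q(t))}$. The phase volume of $\{I(t)\le y\}$ is $\pi y^2$ at all times. Hence the net flux through $\{I(t)=y\}$ is the same for all $y\ge C\eps$. At $y=C\eps$ it is $O(\eps^3)$ per unit time. Therefore
$$\int\Big(\int\chi\,dI(t)\Big)d\fm=O(\eps^3).$$
The inner integral is taken along the path of $(Q(t),I(t))$ from one collision to the next, with the jump replaced by a segment.

Expand $\chi$ around $X_0$ in this identity. The increment of $I(t)$ differs from $\beta\eta$ by the coboundary of a function of size $O(\beta)$. By invariance, this coboundary can be moved onto $\chi$. Thus $\int\chi\eta\,d\fm$ is a sum of integrals of $\beta\partial_I\chi$ and $\beta I^{-1}\partial_Q\chi$ against bounded observables of a single flight, up to $O(\eps^{4/3}L^C)$. The means of these observables differ from their frozen values by $O(\sqrt\eps)$. This proves \eqref{Inv}.

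By (a), the left side of \eqref{Inv} equals $\beta I_*(h*k_\eps)(Q_0)+O(\eps n^{-c})$. Integrating by parts on the right side gives (b), with $D=-2\mathsf a$ and $F=-\mathsf c$.
\end{proof}

Applying (b) with $P_*=1$ shows that
\begin{equation}
\label{FPrime}
|(F*k_\eps)'|\le L^C,
\end{equation}
with $C$ independent of $C_0$.

\section{The full system.}
\label{ScFull}

\subsection{Setting.}
\label{SSSetting}
Fix a domain $\Omega''$ with $\overline{\Omega'}\subset\Omega''$ and compact closure in $\Omega$. Fix also a time horizon $\bar t$. Give each particle its line coordinates $(\theta_l,b_l,\tau_l,v_l)$, where $v_l$ now denotes the speed. Fix a large constant $C_4$.

We first suppose that the initial law is $\mu$ conditioned on a small box in the coordinates $\theta_l$, $b_l-C_4\theta_l$, $\tau_l$, $v_l$, $Q(0)$. The box does not depend on $\eps$. On it $P\ne0$, and the last scatterer visited by each particle is constant. Any absolutely continuous law is a limit in total variation of mixtures of such laws. The box is foliated by $K$-dimensional {\em leaves}, along which only $\Theta=(\theta_1,\dots,\theta_K)$ varies among the above coordinates. The conditional measures on the leaves are $d\Theta$.

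Let $t_N$ be the time of the $N$-th collision in the whole system. Its {\em record} consists of the particle, the scatterer, and the integer parts of $t_N$, $P/\eps$ and the $I_l/\eps$. Let $\zeta$ be the first $N$ at which one of the following happens:
\begin{itemize}
\item the recorded value of $I$ is outside $\Omega''$;
\item the recorded time is at least $\bar t\eps^{-2}$;
\item a particle hits the same scatterer twice in a row.
\end{itemize}
Let $\zeta^*$ be the smaller of $\zeta+Cr$ and the index of the first repeated hit.

The initial law is at most $C\mu$. So the expected number of events of a given type before $\zeta^*$ is at most $C\eps^{-2}$ times their rate under $\mu$. A kick from another particle changes $\dot Q$ by $O(\eps^2)$. Hence a repeated hit requires a collision with $\fc\le C\eps^2$. Such collisions have rate $O(\eps^4)$, so a repeated hit has probability $O(\eps^2)$.

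Call a collision {\em $\delta$-regular} if
\begin{itemize}
\item $\fc>\delta$, and the other particles are more than $\delta$ away from the scatterers;
\item since the previous collision, no particle has passed within $\delta$ of a scatterer with zero relative normal velocity;
\item the numbers whose integer parts are recorded are more than $\delta$ away from the integers.
\end{itemize}
Each condition fails at rate $O(\delta)$. Also, $\fc$ has density $O(\fc)$. Thus
\begin{equation}
\label{Flux}
\E\,\#\{N<\zeta^*\text{ not $\delta$-regular}\}\le C\delta\eps^{-2},\qquad\E\sum_{N<\zeta^*}\fc_N^{-1}\le C\eps^{-2}.
\end{equation}

\subsection{Fronts of one particle.}

\begin{lemma}
\label{LmLeaf}
Fix $k$. For each $N$, on the event $\{N<\zeta^*\}$, the law of the state after collision $N$ is a mixture of curves $W_N$ with the following properties.

(a) $W_N$ is parametrized by $\theta_k$ and carries the uniform measure. It projects to a front of particle $k$.

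(b) The first $N$ records are constant on $W_N$. The coordinates at these collisions have bounded first and second derivatives along $W_N$. For $Q$, $P$ and the speeds these derivatives are $O(\eps)$.

(c) $\E\,\#\{N<\zeta^*:|W_N|<\delta\}\le C\delta\eps^{-2}$ for all $\delta>0$.
\end{lemma}

\begin{proof}
{\bf Step 1: Evolution of leaves.} We show that the image of a leaf is locally a graph over the current $\Theta$. Let $z$ denote $Q$, $P$ and the speeds at the last collision. At a collision of particle $l$, the inverse map $\Psi$ replaces $\theta_l$ by a function $\psi(\Theta)$ and keeps the other angles. Differentiate $b_l\circ\Psi=B(\psi,\theta_l,p\circ\Psi)$. Assume inductively that $Dz$ and $D^2z$ are $O(\eps)$. With $\sD$ and $g$ as in Lemma \ref{LmGrowth}, we get for $m\ne l$
$$\partial_l\psi=-g,\qquad\sD\,\partial_m\psi=-\partial_mb_l+O(\eps),\qquad\sD\,D^2\psi=-D^2b_l(D\Psi,D\Psi)+O(1).$$
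The new value of $\partial_lb_l$ is as in Lemma \ref{LmGrowth}. The other derivatives of $b_l$ become
$$-g\,\partial_mb_l+O(\eps)\qquad\text{and}\qquad-g\,D^2b_l(D\Psi,D\Psi)+O(1).$$
The other $b_m$ are composed with $\Psi$. The times are composed with $\Psi$ and changed by a smooth function. The same is true for $z$, with an extra factor $\eps$.

There is $N_0$ such that every particle takes part in any $N_0$ consecutive collisions. As long as the slopes $\partial_mb_l$ with $m\ne l$ are $O(\eps)$, we have $\|D\Psi\|\le1$ in the maximum norm. Moreover, a product of $N_0$ consecutive such matrices has norm at most $\vartheta$. Consider, in this order,
$$D\tau,\qquad\eps^{-1}Dz,\qquad\eps^{-1}\partial_mb_l\ \ (m\ne l),\qquad D^2b,\qquad D^2\tau,\qquad\eps^{-1}D^2z.$$
Over $N_0$ collisions each of these is multiplied by at most $\vartheta$. It is also increased by a constant which, for small $\eps$, depends only on the bounds for the preceding ones. So all of them stay bounded. Between the collisions of particle $l$, the slope $\partial_lb_l$ changes by $O(\eps^2)$. This closes the induction.

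It follows that the coordinates at collision $N-m$ have derivatives $O(\vartheta^m)$ with respect to the final $\Theta$. The density on the image is $\varrho=\prod_jg_j$. Since $g_j\asymp\fc_j$ and $Dg_j$ is bounded,
\begin{equation}
\label{Dist}
|D\ln\varrho|\le C\sum_m\vartheta^m/\fc_{N-m}.
\end{equation}

{\bf Step 2: Slicing.} Condition on the leaf, on the records and on the current $\theta_l$ for $l\ne k$. Decompose each connected curve into the components of the sets $\{\varrho>y\}$. Cut the long components into pieces of length between $\delta_0/2$ and $\delta_0$. This gives (a) and (b), once $C_1,C_2,C_3$ are chosen large enough.

\medskip
{\bf Step 3: Short curves are rare.} Suppose that collision $N-m$ is $C\delta\vartheta^m$-regular for all $m$. Suppose also that the initial point is $C\delta\vartheta^N$ away from the boundary of the box. Move the final $\theta_k$ by at most $\delta$. Between collisions $N-m-1$ and $N-m$ the orbit moves by $O(\delta\vartheta^m)$. So no collision appears or disappears, and neither their order nor their records change. Hence the curve extends by $\delta$ on both sides. By \eqref{Flux}, the expected number of $N$ for which these assumptions fail is at most $C\delta\eps^{-2}$.

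When they hold, the choice of $y$ produces a component shorter than $\delta$ with probability at most the oscillation of $\ln\varrho$ over this $\delta$-neighborhood. By \eqref{Dist} and \eqref{Flux}, the expected sum of these oscillations is again at most $C\delta\eps^{-2}$.
\end{proof}

By (c), if a bounded quantity has integral $O(y)$ over each $W_N$, then the sum of its expectations over $N<\zeta^*$ is at most
\begin{equation}
\label{Sum}
C\,\E\sum_{N<\zeta^*}\min(1,y/|W_N|)\le C\eps^{-2}y\ln(1/y),\qquad y\le1/2.
\end{equation}

Let $N_j$ be the index of the $j$-th collision of particle $k$, and let $(Q_j,P_j,v_j)$ be its coordinates $z$ after this collision. Let $f$ be $\eta$ or $Y$. Denote by $f_j$ its value on the flight from collision $j$ to collision $j+1$, with $p$ taken just before the latter. We call $w_j$ {\em weights} if $w_j=0$ for $N_j\ge\zeta$, and $w_j$ has bounded $C^1$ norm along every $W_N$ with $N\ge N_j$. For instance, a bounded function of the first $N_j$ records is constant on these curves.

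\begin{lemma}
\label{LmTransfer}
Let $m\le r$ and $\eps^{3/2}\le y\le1/2$. Let $\bar f_j(Q)$ be bounded functions determined by the first $N_j$ records. Suppose that, where $w_j\ne0$, each subfront $W$ of $W_{N_j}$, with $P$ replaced by one of its values, satisfies $|\int_W(f\circ T^m-\bar f_j)|\le y$. Then
$$\Big|\E\sum_jw_j\big(f_{j+m}-\bar f_j(Q_j)\big)\Big|\le C\eps^{-2}y\ln(1/y).$$
\end{lemma}

\begin{proof}
For $N_j\le N\le N_{j+m+1}$, let $\phi_N$ be the prediction of $f_{j+m}$ obtained by applying the recoil map to the state after collision $N$. In other words, we ignore the other particles from then on. The last prediction is $f_{j+m}$ itself. We estimate the $O(r)$ differences $\phi_N-\phi_{N-1}$.

Suppose that collision $N$ involves another particle. It changes the coordinates $(Q,P)$ of particle $k$ by $O(\eps^2)$ and $O(\eps)$ respectively, in $C^1$ along $W_N$, and it leaves $b_k$ and $v_k$ unchanged. Apply case (a) of matching with $d=d'=0$. It gives
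$$\int_{W_N}w_j(\phi_N-\phi_{N-1})=O(r^3\eps^2).$$

Suppose that collision $N$ involves particle $k$. Then $\phi_N=\phi_{N-1}$, unless the recoil map predicts a different scatterer. Over one flight, the extrapolated and the true positions of the piston differ by $O(\eps^2)$. So this requires a collision during the flight which is not $C\eps^2$-regular.

The same matching replaces $\phi_{N_j}$ by $f\circ T^m$ with constant $P$. Each $N$ is used for $O(r)$ values of $j$. By \eqref{Flux} and \eqref{Sum}, all these errors, including those from repeated hits, total $O(r^4L)\ll\eps^{-2}\eps^{3/2}$. One more application of \eqref{Sum} completes the proof.
\end{proof}

\subsection{Averaging.}
For terms of order $\eps^2$ we need only the following version of Anosov's theorem (cf.\ \cite{A60, W07}).

\begin{lemma}
\label{LmAver}
Let $R^\eps$ be uniformly bounded functions on the phase space which converge almost everywhere to $R$. Let $\bar R(I)$ be the conditional expectation of $R$ given $I$. Then
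$$\E\max_{t\le t_\zeta}\Big|\eps^2\sum_{s=0}^{\lfloor t\rfloor}\big[R^\eps(\mathbf x(s))-\bar R(I(s))\big]\Big|\to0.$$
\end{lemma}

\begin{proof}
By invariance, changing the summand changes the left side by at most $C$ times the $L^1(\mu)$ norm of the change over a neighborhood of $\{I\in\Omega''\}$. Let $\mathcal F_\eps$ be the time one map. Each billiard flow is mixing (\cite{CM06}), so $\mathcal F_0$ is ergodic on the level sets of $X=(Q,P,I)$. By the mean ergodic theorem, $R$ is $L^1$-close to the sum of a function of $X$ and a coboundary $f\circ\mathcal F_0-f$ with $f$ continuous. The coboundary is close to $f\circ\mathcal F_\eps-f$, which telescopes. So only the conditional expectation given $X$ matters.

A function of $X$ with zero mean on the periodic orbits is $L^1$-close to the derivative of a smooth $f(X)$ along the flow of $\frac12P^2+U_I$. Put $S^\eps=(f\circ\mathcal F_\eps-f)/\eps$. Before $\zeta$ these functions are bounded, and they converge almost everywhere. The mean force exerted by particle $k$ is $|v_k|^2A_k'/(2A_k)$, and the mean change of $I_k$ is zero. So the conditional expectation of the limit given $X$ is the above derivative. Finally, $\eps^2\sum_sS^\eps=O(\eps)$.
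\end{proof}

\section{Proofs of the theorems.}
\label{ScProofs}

\begin{proof}[Proof of Theorem \ref{ThMain}]
Let $\sigma\le\sigma'\le\zeta$ be stopping times for the records. Let $\Xi$, with $|\Xi|\le1$, be a function of the records up to $\sigma$. We first show that there are bounded functions $\mathfrak b_k(I)$ such that, for smooth $G$ and $\cL'=\sum_k(\mathfrak b_k\partial_k+\frac12a_k\partial_k^2)$,
\begin{equation}
\label{Mart}
\E\,\Xi\Big[G(I(t_{\sigma'}))-G(I(t_\sigma))-\eps^2\sum_{t_\sigma\le s<t_{\sigma'}}\cL'G(I(s))\Big]\to0
\end{equation}
uniformly in $\sigma,\sigma',\Xi$. Here $s$ runs over integers.

\medskip
{\bf Step 1: Expansion.} Up to $O(\eps)$, we may replace $I_k$ by the function which equals $v_j\sqrt{A_k(Q_j)}$ between collisions $j$ and $j+1$ of particle $k$. Call $R_j$ {\em tame} if it is bounded, depends on boundedly many neighboring flights, and converges almost everywhere as $\eps\to0$. Lemma \ref{LmAver} applies to sums of tame terms, after grouping them into unit time intervals. Below, $\sum'$ denotes the sum over $j$ with $\sigma\le N_j<\sigma'$, for a fixed $k$.

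By \eqref{Step}, collision $j+1$ changes $I_k$ by $\eps P_j\eta_j+\eps^2\cdot(\text{tame})$. The tame term includes the recoil and the kicks from the other particles. So this collision changes $G$ by
$$\eps w_j\eta_j+\eps^2R_j,\qquad w_j=P_j\,\partial_kG(I(t_{N_j})),$$
with $R_j$ tame. Put $\Gamma_j=(w_j-w_{j-1})/\eps$. It is tame. By Lemma \ref{LmLeaf}(b), both $w_j$ and $\Gamma_j$ become weights after multiplication by $\Xi\,1_{\sigma\le N_j<\sigma'}$. Summing by parts,
\begin{equation}
\label{Lag}
\eps{\sum}'w_j\eta_j=\eps{\sum}'w_j\eta_{j+r}+\eps^2\sum_{m<r}{\sum}'\Gamma_j\eta_{j+m}+O(\eps r).
\end{equation}

Multiply \eqref{Lag} by $\Xi$ and take the expectation. By Lemmas \ref{LmCrude} and \ref{LmTransfer}, the terms with $m_0\le m<r$ contribute $O(e^{-m_0^c})+O(r\eps L^C)$. The terms with $m<m_0$ are tame. Their averages form a convergent series by \eqref{Corr}, since averaging over the other particles turns $\Gamma_j$ into an observable of bounded order. So we may let $\eps\to0$ and then $m_0\to\infty$.

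\medskip
{\bf Step 2: The main term.} It remains to evaluate $\eps\,\E\,\Xi\sum'w_j\eta_{j+r}$. Divide the recorded time into $O(\eps^{-1}\lambda^{-1})$ blocks of length $\lambda/\eps$. On each block $Q$, $P$, $I$ and $w_j$ change by $O(\lambda)$. Let $P_*$ and $I_*$ be the first recorded values of $P$ and $I_k$ in the block.

On the blocks with $|P_*|<L^{-C_0}$ we have $w_j=O(L^{-C_0})$. By Lemmas \ref{LmCrude} and \ref{LmTransfer} they contribute $O(L^{C-C_0})$. This tends to zero for large $C_0$.

On the other blocks, Proposition \ref{PrDrift}(a) and Lemma \ref{LmTransfer} allow us to replace $\eta_{j+r}$ by $\eps P_*h(Q_j)/(I_*\omega(Q_j))$, with total error $o(1)$. Apply Lemma \ref{LmTransfer} again, with $f=Y$, $m=L$ and the second bound of Lemma \ref{LmCrude}. It replaces $\eps P_*/(I_*\omega(Q_j))$ by $Q_{j+L+1}-Q_{j+L}$. By the bound on $h'$, we may then replace $h(Q_j)$ by its mean between these two points.

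So a block contributes $\eps w_*\int h\,dQ+o(\eps\lambda)$. Here $w_*$ is any value of $w_j$ on the block, and the integral is taken between the initial and the final positions of the piston. Replacing $h$ by $h*k_\eps$ changes the integral by at most $\eps^{1/3}L^C=o(\lambda)$. We now use Proposition \ref{PrDrift}(b), and add the blocks with the help of \eqref{FPrime}. The same bound lets us put back the blocks with small $P_*$. Up to $o(1)$, the main term is the expectation of
$$\eps\,\Xi{\sum}'w_j\Big[D(Q_j)(Q_{j+1}-Q_j)+(F*k_\eps)(Q_{j+1})-(F*k_\eps)(Q_j)\Big].$$
After summing by parts this becomes
$$\eps^2\,\Xi{\sum}'\big[w_jD(Q_j)P_jY_j/v_j-\Gamma_jF(Q_j)\big]+o(1),$$
which is a sum of tame terms.

\medskip
{\bf Step 3: The second order coefficients.} Lemma \ref{LmAver} now gives \eqref{Mart} for some operator of second order with bounded coefficients. Second derivatives of $G$ arise from $R_j$ and from $\Gamma_j$. The terms with $\partial_k\partial_lG$, $l\ne k$, contain the increment of $I_l$ over a flight of particle $k$. For $\eps=0$ the particles are independent given $X$, so these terms have zero mean. The term $\Gamma_jF(Q_j)$ contributes no second derivatives, since $\nu(\eta)=0$. What is left is
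$$\partial_k^2G\cdot P^2\Big(\frac12\nu(\eta^2)+\sum_{m\ge1}\nu(\eta\cdot\eta\circ T_*^m)\Big)=\frac12P^2\sigma_k^2\,\partial_k^2G$$
per collision. Multiplying by the collision rate $I_k\omega_k$ and averaging over the periodic orbit gives $\frac12a_k\partial_k^2G$. This proves \eqref{Mart}.

\medskip
{\bf Step 4: The limit.} Apply \eqref{Mart} to $G=I_k$ and $G=I_k^2$. It shows that over a time $\delta\eps^{-2}$ following any stopping time, the mean square increment of the stopped process is at most $C\delta+o(1)$. By Aldous' criterion the rescaled processes are tight. Their limits are continuous, because the jumps are $O(\eps)$.

Before stopping, the law of $I$ at any time is at most $C\rho\,dI$. So in passing to the limit in \eqref{Mart} we may approximate $\mathfrak b_k$ in $L^1$ by continuous functions. Hence every limit solves the martingale problem for $\cL'$ up to the exit from $\Omega''$. This problem is well posed (\cite{SV79}). By the approximation described in \S\ref{SSSetting}, the convergence holds for all absolutely continuous initial laws.

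To find $\mathfrak b_k$, start from $\mu$ conditioned on $\{I\in\Omega''\}$, and let $G_1,G_2\in C_c^\infty(\Omega'')$. Reversing the velocities preserves $\mu$ and $I$. So the expectation of $G_1(I(0))G_2(I(t/\eps^2))$, over the orbits which stay in $\Omega''$, is symmetric in $G_1$ and $G_2$. For the limiting process, the probability of reaching $\partial\Omega''$ from their supports by time $t$ is $o(t)$. Differentiating at $t=0$, we obtain
$$\int G_1\,\cL'G_2\,\rho\,dI=\int G_2\,\cL'G_1\,\rho\,dI.$$
This forces $\mathfrak b_k=\partial_k(\rho a_k)/(2\rho)$, that is, $\cL'=\cL$. Finally, the exit time from the smooth domain $\Omega'$ is almost surely a continuous functional of an elliptic diffusion. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThTherm}]
The assumptions imply (A1). Put $E(I)=\cE-\min U_I$. Then $\Omega=\{I\in(0,\infty)^K:E(I)>0\}$ is bounded, connected and of full measure. The function $E$ is smooth, with nonzero gradient on $\{E=0\}$. The periods are bounded, and $P^2\le2E$. Hence
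$$\rho a_k\le CI_k^2E(I).$$
Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$G_\delta=\big[1-\chi(\ln E/\ln\delta)\big]\prod_k\chi(I_k/\delta).$$
These functions have compact support in $\Omega$ and tend to $1$ as $\delta\to0$. Moreover
$$\sum_k\int\rho a_k(\partial_kG_\delta)^2\,dI\le C\delta+C/|\ln\delta|.$$
By \cite[Theorem 1.6.3]{FOT11}, the diffusion is recurrent, and so it never leaves $\Omega$. Exhausting $\Omega$ by smooth domains, we deduce (a) from Theorem \ref{ThMain}.

By (a) and Lemma \ref{LmAver}, the time average in (b) converges in law, as $\eps\to0$, to the time average of $\bar f$ along the diffusion. The diffusion is elliptic on a connected domain and has the finite invariant measure $\rho\,dI$. So it is ergodic, and (b) follows. Given $Q$, the measure $\mu$ is uniform on a sphere in the $2K+1$ velocity coordinates. Hence $\mu(|v_k|^2)=2\mu(P^2)$ for all $k$.
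\end{proof}

\section{Conclusions.}
\label{ScConcl}

We have shown that a piston with no internal degrees of freedom does conduct heat between dispersing chambers. The transfer takes a time proportional to the mass of the piston, and its rate is given by the Green--Kubo formula \eqref{Gen}. Hyperbolicity was used to prove that the drift depends only on the slow variables. The value of the drift then came from Liouville's theorem and time reversal.

Our assumptions exclude a flat piston sliding in a straight tube, because such chambers have corners and infinite horizon. They also exclude collisions of the piston with the fixed scatterers. Both cases would require substitutes for Lemma \ref{LmGrowth} and for \eqref{SYZ}. Finally, our constants depend on $K$. It would be interesting to let the number of particles grow with the mass of the piston, and to recover the deterministic relaxation described in \cite{GPL03}.

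\end{document}
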